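\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amssymb,amsmath}
\usepackage[colorlinks,linkcolor={blue},citecolor={blue},urlcolor={black}]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\norm}[1]{\lVert#1\rVert}
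\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}

\title{Cutoff for random walks on conjugacy classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We consider the random walk on an arbitrary finite group $G$ whose
  steps are drawn from a conjugacy class. We prove that cutoff in total
  variation is equivalent to Peres' product condition whenever the
  mixing time is large compared with $\log\log|G|$, and we show that
  this restriction is sharp. In a finite simple group of Lie type of
  rank $r$, every class whose mixing time is large compared with
  $\log r$ exhibits cutoff. The proof combines the monotonicity of
  non-local gradients under convolution with a sharp threshold argument.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

A Markov chain exhibits cutoff if its distance to equilibrium falls from
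almost $1$ to almost $0$ in a period that is negligible compared with the
mixing time. The phenomenon was discovered by Diaconis and Shahshahani
\cite{DS81} for random transpositions and has since been found in many
models, see \cite{Dia96,LP17}. In 2004 Peres proposed that it should be
governed by the \emph{product condition}, which asks that the spectral
gap times the mixing time tends to infinity. This condition is necessary,
but examples of Aldous and of Pak show that it is not sufficient in
general \cite[Ch.~18]{LP17}. Deciding for which families of chains it is
sufficient is a central problem in the subject. Positive answers are
known for birth and death chains \cite{DLP10}, for trees \cite{BHP17} and
for non-negatively curved diffusions \cite{Sal25}.

The purpose of this article is to decide the question for random walks on
conjugacy classes, the setting in which cutoff was first observed. We
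show that the product condition implies cutoff provided that
\begin{equation}\label{eq:intro}
  \tmix~\gg~\log\log|G|\ ,
\end{equation}
where $\tmix$ is the number of steps needed to mix on the group $G$, and
that it need not do so when the two sides are comparable. No other
information about the group or the class is required.

\medskip

Let us compare this with two lines of earlier work.

The first treats specific groups. For symmetric groups, cutoff was proved
for all classes of support $o(n)$ by Berestycki and \c{S}eng\"ul
\cite{BS19}, and larger classes are covered by Olesker-Taylor, Teyssier
and Th\'evenin \cite{OTT25}. These results also locate the cutoff. Less
is known for groups of Lie type. Larsen and Tiep \cite{LT24} showed that
the mixing time of a class $C$ has order $\log|G|/\log|C|$, but to our
knowledge cutoff has been established only for special classes, such as
the transvections in $SL_n(q)$ treated by Hildebrand \cite{Hil92}.

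The second line, opened by Salez \cite{Sal24}, derives cutoff from
non-negative curvature, a property that all conjugation invariant walks
enjoy. It was developed further in \cite{HHPS24,PS25,Oka26}. On discrete
spaces the resulting criteria ask for more than the product condition.
Typically, the mixing time must exceed the relaxation time by a power of
$\log|C|$, or it must exceed the inverse modified logarithmic Sobolev
constant by a factor $\log\log|C|$. Both requirements already fail for
transvections. A criterion of a different kind, which applies under
strictly positive curvature, is given in \cite{PS26}.

\medskip

One ingredient of our proof parallels an idea from Erbar's work \cite{Erb14} on the
gradient flow structure of L\'evy processes. There, the gradient of a
density is an object defined on pairs of points joined by a jump. If the
jump kernel is translation invariant, convolution acts on both points at
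once, so convex homogeneous functionals such as the non-local action and
Fisher information can only decrease under it. A similar mechanism applies
to conjugation invariant walks, and we use it in a pathwise form. We do not
need the transport distance of \cite{Erb14} itself. The outcome is a
pointwise counterpart, with exponentially small exceptions, of the
submodularity of entropy due to Kaimanovich and Vershik \cite{KV83}.

We combine it with the theory of sharp thresholds of Friedgut and Bourgain
\cite{Fri99}, in the form given to it by Keevash, Lifshitz, Long and
Minzer \cite{KLLM24}. Sharp thresholds have been used in a related way for
the decoding of linear codes \cite{TZ00,KKMPSU17}. The idea of proving
cutoff through concentration of the information density comes from
\cite{Sal24}.

\subsection*{Main results}

Let $\Gamma$ be a finite group and $\mu$ a probability measure on
$\Gamma$. Let $G$ be the subgroup generated by $\supp\mu$ and $\pi$ the
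uniform measure on $G$. A number $m\in(0,1]$ is fixed throughout.

\begin{assumption}\label{ass:standing}
  The measure $\mu$ is invariant under conjugation by $\Gamma$, and each
  conjugacy class of $\Gamma$ contained in $\supp\mu$ has mass at least
  $m$. The random walk on $G$ with step distribution $\mu$ is aperiodic.
\end{assumption}

The main examples are the uniform measure on one class, with $m=1$, and
its lazy version, with $m=1/2$. We do not assume that $\mu$ is symmetric.
Since $G$ may be smaller than $\Gamma$, the setting includes walks on an
abelian group whose steps form an orbit of a group of automorphisms.

We write $\mu_k$ for the $k$-fold convolution of $\mu$ and set
\begin{equation*}
  d(k):=\norm{\mu_k-\pi}_{\TV}\ ,\quad
  \tmix(\eps):=\min\{k: d(k)\le\eps\}\ ,\quad \tmix:=\tmix(1/4)\ .
\end{equation*}
Convolution with $\mu$ is a normal operator on $L^2(G,\pi)$. Its norm on
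functions of mean zero is
\begin{equation}\label{eq:lambda}
  \lambda~=~\max_{\chi\neq1}\Big|\sum_s\mu(s)\frac{\chi(s)}{\chi(1)}\Big|~<~1\ ,
\end{equation}
where $\chi$ runs over the non-trivial irreducible characters of $G$. We
consider sequences of such walks and suppress the index. A sequence
exhibits \emph{cutoff} if $\tmix(1-\eps)/\tmix(\eps)\to1$ for every
$\eps\in(0,1/2)$.

\subsubsection*{The product condition}

Our first main result reads as follows.

\begin{theorem}\label{thm:main}
  Consider a sequence of walks satisfying Assumption \ref{ass:standing}
  with $|G|\to\infty$ and $\log\log|G|=o(\tmix)$. Then the sequence
  exhibits cutoff if and only if $(1-\lambda)\,\tmix\to\infty$.
\end{theorem}

Counting the points that can be reached in $k$ steps gives
\begin{equation}\label{eq:counting}
  |\supp\mu|^{\tmix}~\ge~\tfrac34|G|\ .
\end{equation}
Hence \eqref{eq:intro} holds automatically for classes of size
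$|G|^{o(1/\log\log|G|)}$.

The lower bound on the mass of the classes cannot be dropped. This is
shown by Pak's example, in which a rare jump to a uniform point is added
to the walk on the hypercube. Our second main result shows that
\eqref{eq:intro} cannot be weakened, even for a single class.

\begin{theorem}\label{thm:sharp}
  There is a sequence of walks, each uniform on a single conjugacy class,
  with $|G|\to\infty$, $\lambda\le3/4$ and $\tmix\asymp\log\log|G|$, which
  does not exhibit cutoff.
\end{theorem}

\subsubsection*{Groups of Lie type}

For simple groups of Lie type the spectral gap is bounded below, and a
slightly stronger form of Theorem \ref{thm:main} yields a statement that
is uniform in the size of the field.

\begin{corollary}\label{cor:lie}
  Consider a sequence of finite simple groups $G$ of Lie type of rank
  $r$, over arbitrary finite fields, and let $\mu$ be uniform on a
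  non-trivial conjugacy class $C$ of $G$. If $\tmix/\log(2r)\to\infty$,
  then cutoff occurs. This is the case whenever
  $\log|C|=o\big(\log|G|/\log(2r)\big)$.
\end{corollary}

For instance, in $PSL_n(q)$ there is cutoff for the class of any
non-scalar matrix having an eigenspace of codimension $o(n/\log n)$. Our
method does not locate the cutoff, and it leaves open the classes in
groups of Lie type with $\tmix=O(\log r)$.

\medskip

Let us sketch the argument. Let $Z$ be the logarithm of the density of
$\mu_k$, evaluated at the position of the walk. It is a function of $k$
independent steps. If there is no cutoff, a suitable bounded function of
$Z$ has non-trivial variance at a time when its total influence is
bounded. Small increments of $Z$ cannot account for this variance, so a
bounded set of steps must have a decisive effect. By submodularity, one
step of the set then removes a fixed fraction of $Z$. By conjugation
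invariance, a typical step does the same. But $Z\le\log|G|$, so this can
go on for only $O(\log\log|G|)$ steps.

\subsection*{Organization of the paper}

Section \ref{sec:gradient} introduces the non-local gradient and proves
its monotonicity together with a dissipation estimate. Section
\ref{sec:variance} contains a variance bound on product spaces. Theorem
\ref{thm:main} is proved in Section \ref{sec:cutoff}. In Section
\ref{sec:examples} we deduce Corollary \ref{cor:lie} and construct the
example of Theorem \ref{thm:sharp}.

\section{The non-local gradient}\label{sec:gradient}

In this section we study how the density of the walk changes along a
single jump. Let $g_1,g_2,\dots$ be independent with law $\mu$, and let
$f_k=|G|\mu_k$ be the density of $\mu_k$ with respect to $\pi$. It is
invariant under conjugation by $\Gamma$. For a finite set $A$ of indices
let $X_A$ be the product of the $g_i$, $i\in A$, in increasing order, and
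put
\begin{equation*}
  Z(A)~:=~\log f_{|A|}(X_A)\ .
\end{equation*}
With $[k]=\{1,\dots,k\}$ we abbreviate $X_k=X_{[k]}$, $Z_k=Z([k])$ and
$U_k=Z_{k-1}-Z_k$. We write $A+i$ for $A\cup\{i\}$ and $g_S$ for
$(g_i)_{i\in S}$. Note that $Z_0=\log|G|$.

The next lemma relates $Z_k$ to the distance from equilibrium.

\begin{lemma}\label{lem:tv}
  For all $k,j\ge0$ and $L\ge0$ we have
  \begin{align}
    1-d(k)~&\le~\PP(Z_k\le L)+e^{-L}\ ,\label{eq:tv1}\\
    d(k+j)~&\le~\PP(Z_k>L)+e^{L/2}\lambda^j\ .\label{eq:tv2}
  \end{align}
\end{lemma}

\begin{proof}
  The first bound follows from $1-d(k)=\E\min(1,e^{-Z_k})$. For the
  second, split $f_k$ according to whether $f_k\le e^L$. The part above
  $e^L$ has mass $\PP(Z_k>L)$. The other part has $L^2(\pi)$-norm at most
  $e^{L/2}$, so after $j$ steps it lies within $e^{L/2}\lambda^j$ of its
  mean in $L^2(\pi)$.
\end{proof}

Conjugation invariance allows us to move steps to either end of the
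product. For $i\notin A$ let
\begin{equation*}
  X_A^i~:=~X_{\{j\in A:\,j>i\}}\,X_{\{j\in A:\,j<i\}}
\end{equation*}
be the product in the cyclic order starting after $i$. It has law
$\mu_{|A|}$. Since $X_A$ is conjugate to $X_A^i$, and $X_{A+i}$ to
$X_A^ig_i$, we have
\begin{equation}\label{eq:rotate}
  Z(A)=\log f_{|A|}(X_A^i)\ ,\qquad Z(A+i)=\log f_{|A|+1}(X_A^ig_i)\ .
\end{equation}
In particular, $(Z(A),Z(A+i))$ has the law of $(Z_{|A|},Z_{|A|+1})$.

\begin{lemma}\label{lem:delete}
  Let $A\subset B$. Then $X_B=HX_A$, where $H$ has law
  $\mu_{|B\setminus A|}$ and is independent of
  $(g_j)_{j\notin B\setminus A}$. For $i\notin B$ the same holds with
  $X_B^i,X_A^i$ in place of $X_B,X_A$.
\end{lemma}

\begin{proof}
  Take for $H$ the ordered product of the elements
  $X_{A\cap[j]}\,g_j\,X_{A\cap[j]}^{-1}$ over $j\in B\setminus A$. Given
  the steps outside $B\setminus A$, these are independent with law $\mu$.
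  The second claim is the first one for a different order of the indices.
\end{proof}

Assumption \ref{ass:standing} will also enter through the following
remark. If $\alpha\ge0$ is a function on $\supp\mu$ that is invariant
under conjugation by $\Gamma$, then
\begin{equation}\label{eq:class}
  \max\alpha~\le~\frac1m\sum_s\mu(s)\alpha(s)\ .
\end{equation}

We now define the non-local gradient, in multiplicative form, by
\begin{equation*}
  R_k(x,s)~:=~\frac{f_{k+1}(xs)}{f_k(x)}\qquad\text{whenever }f_k(x)>0\ .
\end{equation*}
Thus $Z(A)-Z(A+i)=-\log R_{|A|}(X_A^i,g_i)$. As $k$ increases, numerator
and denominator are convolved with the same kernel. Hence
$\sum_x\Phi\big(f_k(x),f_{k+1}(xs)\big)$ is non-increasing in $k$ for each
convex and positively homogeneous $\Phi$. This is the analogue of the
monotonicity of the action in \cite{Erb14}. We need the following pathwise
version.

\begin{proposition}[Monotonicity under convolution]\label{prop:monotone}
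  Let $H$ and $X$ be independent with laws $\mu_j$ and $\mu_k$. Then for
  every $s\in G$ we have
  \begin{equation*}
    \E\big[R_k(X,s)\,\big|\,HX\big]~\le~R_{k+j}(HX,s)\ .
  \end{equation*}
\end{proposition}

\begin{proof}
  Given $HX=y$, the probability of $H=h$ is
  $\mu_j(h)f_k(h^{-1}y)/f_{k+j}(y)$. The conditional expectation is
  therefore at most
  \begin{equation*}
    \sum_h\frac{\mu_j(h)f_{k+1}(h^{-1}ys)}{f_{k+j}(y)}
    ~=~\frac{f_{k+j+1}(ys)}{f_{k+j}(y)}\ .\qedhere
  \end{equation*}
\end{proof}

\begin{corollary}\label{cor:submodular}
  Let $A\subset B$, $i\notin B$ and $\ell\ge0$. Each of the following
  inequalities fails with probability at most $e^{-\ell}$:
  \begin{align}
    Z(A)~&\ge~-\ell\ ,\label{eq:positive}\\
    Z(B)~&\le~Z(A)+\ell\ ,\label{eq:decreasing}\\
    Z(B)-Z(B+i)~&\le~Z(A)-Z(A+i)+\ell\ .\label{eq:submodular}
  \end{align}
\end{corollary}

\begin{proof}
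  All three follow from Markov's inequality. For the first, note that
  $\E e^{-Z(A)}\le1$. For the second, write $X_B=HX_A$ as in Lemma
  \ref{lem:delete}, so that
  \begin{equation*}
    \E\big[e^{Z(B)-Z(A)}\,\big|\,H\big]~\le~\sum_x\pi(x)f_{|B|}(Hx)~=~1\ .
  \end{equation*}
  For the third, write $X_B^i=HX_A^i$ with $H,X_A^i,g_i$ independent.
  Proposition \ref{prop:monotone} shows that
  $R_{|A|}(X_A^i,g_i)/R_{|B|}(X_B^i,g_i)$ has expectation at most $1$.
\end{proof}

Next we turn to the dissipation along the walk. For $\beta\in(0,1/2]$ set
\begin{equation*}
  V_k:=e^{-\beta Z_k}\ ,\quad
  b(u):=1-e^{-\beta u}-\beta(1-e^{-u})\ ,\quad
  \cD_k^\beta:=\E\big[V_k\,b(U_k)\big]\ .
\end{equation*}
As $\beta\to0$, the quantity $\cD^\beta_k/\beta$ tends to
$\E[U_k-1+e^{-U_k}]$, a discrete time version of the non-local Fisher
information. Keeping $\beta$ positive discards the values of $Z_k$ far
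above $1/\beta$.

\begin{lemma}[Dissipation]\label{lem:dissipation}
  For all $u\in\R$ we have
  \begin{align}
    \beta(1-e^{-u/2})^2~&\le~b(u)\ ,\label{eq:b1}\\
    (1-e^{-\beta u})^2~&\le~2\min\big(1,\beta(2+u_+)\big)\,b(u)\ .\label{eq:b2}
  \end{align}
  Moreover, $\sum_{k\ge1}\cD_k^\beta\le1$.
\end{lemma}

\begin{proof}
  All terms vanish at $u=0$, and $b'(u)=\beta(e^{-\beta u}-e^{-u})$. This
  has the same sign as $\beta(e^{-u/2}-e^{-u})$ and at least the same
  modulus, which gives \eqref{eq:b1}. The derivative of the left hand side
  of \eqref{eq:b2}, divided by $b'(u)$, equals
  \begin{equation*}
    2\,\frac{1-e^{-\beta u}}{1-e^{-(1-\beta)u}}~\in~(0,2]\ .
  \end{equation*}
  For $u>0$ this is at most $2\beta(2+u)$, because
  $1-e^{-u/2}\ge u/(2+u)$. For $u<0$ it is at most
  $2\beta/(1-\beta)\le4\beta$ by convexity of the exponential. Integration
  gives \eqref{eq:b2}.

  Given $X_k=y$, the probability of $g_k=s$ is
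  $\mu(s)f_{k-1}(ys^{-1})/f_k(y)$. Hence $\E[e^{-U_k}\,|\,X_k]\le1$, and
  therefore
  \begin{equation*}
    \cD_k^\beta~\le~\E\big[V_k(1-e^{-\beta U_k})\big]~=~\E V_k-\E V_{k-1}\ .
  \end{equation*}
  The sum telescopes, and $\E V_k=\int f_k^{1-\beta}\,d\pi\le1$ by
  Jensen's inequality.
\end{proof}

\section{A variance bound on product spaces}\label{sec:variance}

In this section we prove the sharp threshold estimate that we need. It is
a variant of Bourgain's theorem \cite{Fri99} for real valued functions, in
which small and large increments are treated separately. No group
structure is used here.

Let $F$ be a function of independent random variables $g_1,\dots,g_k$ with
finitely many values. We denote by $\E_i$ the average over $g_i$ and put
$L_i=\mathrm{id}-\E_i$. For $S\subset[k]$ let $\E_S$ and $L_S$ be the
corresponding products over $i\in S$. The Efron--Stein decomposition
$F=\sum_TF_T$ is given by $F_T=L_T\E_{[k]\setminus T}F$. We define
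\begin{equation*}
  \cT F:=\sum_T2^{-|T|}F_T\ ,\qquad
  I_S(F):=\E\big[(L_SF)^2\,\big|\,g_S\big]\ .
\end{equation*}
We have $L_SF=\sum_{T\supset S}F_T$, and the terms of this sum are
orthogonal given $g_S$. Thus
\begin{equation}\label{eq:IS}
  I_S(F)~=~\sum_{T\supset S}\E\big[F_T^2\,\big|\,g_S\big]\ .
\end{equation}

The following is a form of the global hypercontractive inequality of
\cite{KLLM24}. We include a short proof.

\begin{lemma}\label{lem:hyper}
  For all functions $F,F'$ we have
  \begin{equation*}
    \E\big[(\cT F)^2(\cT F')^2\big]~\le~\sum_{S\subset[k]}\E\big[I_S(F)I_S(F')\big]\ .
  \end{equation*}
\end{lemma}

\begin{proof}
  We argue by induction on $k$, the case $k=0$ being trivial. Let $\cT'$
  be the operator $\cT$ in the first $k-1$ variables. Then $\cT F=x+y/2$
  with $x=\cT'\E_kF$ and $y=\cT'L_kF$, and likewise $\cT F'=z+w/2$. We
  expand the product and use $\E_ky=\E_kw=0$ together with
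  \begin{equation*}
    xyzw\le\frac{x^2w^2+y^2z^2}{2}\ ,\quad
    xyw^2\le x^2w^2+\frac{y^2w^2}{4}\ ,\quad
    y^2zw\le y^2z^2+\frac{y^2w^2}{4}\ .
  \end{equation*}
  This gives
  \begin{equation*}
    \E\big[(\cT F)^2(\cT F')^2\big]~\le~\E\big[x^2z^2+x^2w^2+y^2z^2+y^2w^2\big]\ .
  \end{equation*}
  Apply the induction hypothesis to each term for fixed $g_k$ and then
  average over $g_k$. For $k\notin S$ we have
  $I_S(F)=I_S(\E_kF)+I_S(L_kF)$. So the first three terms contribute at
  most $\sum_{S\not\ni k}\E[I_S(F)I_S(F')]$, and the last one at most the
  corresponding sum over $S\ni k$.
\end{proof}

\begin{proposition}[Variance bound]\label{prop:variance}
  Let $F$ take values in $[0,1]$, let $D\ge1$ be an integer and let
  $\theta,\zeta\ge0$. Suppose that for each $S$ with $1\le|S|\le D$ there
  is a function $F^S$, not depending on $g_S$, such that
  \begin{equation*}
    \Theta_S:=\E\big[(F-F^S)^2\,\big|\,g_S\big]
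    \qquad\text{satisfies}\qquad\E(\Theta_S-\theta)_+\le\zeta\ .
  \end{equation*}
  Let $\Delta_i:=F-F^{\{i\}}=\Delta_i'+\Delta_i''$ be any decomposition,
  and put
  \begin{equation*}
    J=\sum_i\E\Delta_i^2\ ,\qquad J'=\sum_i\E(\Delta_i')^2\ ,\qquad
    J''=\sum_i\E|\Delta_i''|^{4/3}\ .
  \end{equation*}
  Then, with a constant $C_D$ depending only on $D$,
  \begin{equation*}
    \Var F~\le~\frac JD+\sqrt{JJ'}+C_D\,(J'')^{3/4}\big(\theta+k^D\zeta\big)^{1/4}\ .
  \end{equation*}
\end{proposition}

\begin{proof}
  Put $P=\sum_{|T|\le D}F_T$. Since $L_iF=L_i\Delta_i$, we have
  \begin{equation*}
    \sum_i\E(L_iP)^2~\le~\sum_i\E(L_iF)^2~=~\sum_T|T|\,\E F_T^2~\le~J\ .
  \end{equation*}
  Moreover, $\E(L_iP)^2=\E[F\,L_iP]=\E[\Delta_i\,L_iP]$. Using H\"older's
  inequality we obtain
  \begin{equation*}
    \Var F~\le~\frac JD+\sum_i\E(L_iP)^2
    ~\le~\frac JD+\sqrt{JJ'}+(J'')^{3/4}\Big(\sum_i\E(L_iP)^4\Big)^{1/4}\ .
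  \end{equation*}

  To estimate the last sum, write $L_iP=\cT W_i$ with
  $W_i=\sum_{T\ni i,\,|T|\le D}2^{|T|}F_T$. By \eqref{eq:IS} we have
  $I_S(W_i)\le4^D\,\E[I_{S\cup\{i\}}(P)\,|\,g_S]$. Lemma \ref{lem:hyper}
  and Jensen's inequality give
  $\E(L_iP)^4\le2\cdot16^D\sum_{S\ni i}\E[I_S(P)^2]$, and hence
  \begin{equation}\label{eq:fourth}
    \sum_i\E(L_iP)^4~\le~2D\,16^D\sum_{1\le|S|\le D}\E\big[I_S(P)^2\big]\ .
  \end{equation}

  Let $1\le|S|\le D$. Then $I_S(P)\le I_S(F)\le4^D$. Furthermore,
  \begin{equation*}
    L_SF~=~\sum_{S'\subset S}(-1)^{|S'|}\,\E_{S'}(F-F^S)\ ,
  \end{equation*}
  which implies $I_S(F)\le2^D\sum_{S'\subset S}\E_{S'}\Theta_S$. It
  follows that $I_S(P)\le4^D\theta+Y_S$ with $Y_S\ge0$ and
  $\E Y_S\le4^D\zeta$. Therefore
  \begin{equation*}
    \E\big[I_S(P)^2\big]~\le~4^D\theta\,\E I_S(P)+16^D\zeta\ .
  \end{equation*}
  There are at most $k^D$ such sets $S$, and
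  $\sum_S\E I_S(P)=\sum_{|T|\le D}2^{|T|}\E F_T^2\le2^D$. Inserting this
  in \eqref{eq:fourth} completes the proof.
\end{proof}

\section{The product condition implies cutoff}\label{sec:cutoff}

We now prove Theorem \ref{thm:main}. Given $\beta\in(0,1/2]$ and a time
$k$, we will apply Proposition \ref{prop:variance} to
\begin{equation}\label{eq:F}
  F:=\phi(Z_k)\ ,\qquad F^S:=\phi\big(Z([k]\setminus S)\big)\ ,
  \qquad\text{where }\phi(z):=e^{-\beta z_+}\ .
\end{equation}
The notation $\Theta_S$ refers to this choice from now on. Note that
$\phi$ is $\beta$-Lipschitz and that $F=\min(V_k,1)$.

\begin{proposition}[Concentration]\label{prop:concentration}
  Let $\eps>0$ and $K\ge1$. Consider a sequence of walks, with parameters
  $\beta\to0$ and times $k\to\infty$, such that $d(k)\le1-\eps$ and
  $k\cD_k^\beta\le K$. Assume that for each fixed $D$ there is a sequence
  $\theta\to0$ with
  \begin{equation}\label{eq:global}
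    \max_{1\le|S|\le D}\E(\Theta_S-\theta)_+~=~o(k^{-D})\ .
  \end{equation}
  Then $\beta\,(Z_k)_+\to0$ in probability.
\end{proposition}

\begin{proof}
  Fix $\eta\in(0,1)$. Let $\Delta_i''$ be the part of $\Delta_i$ on the
  event $\beta\big(Z([k]\setminus\{i\})-Z_k\big)>\eta$, and let
  $\Delta_i'$ be the remainder. By \eqref{eq:rotate} their laws do not
  depend on $i$, so we may take $i=k$. Since
  $V_{k-1}=V_ke^{-\beta U_k}$, we have
  \begin{equation*}
    |\Delta_k|~\le~\min(V_k,1)\,\big|1-e^{-\beta U_k}\big|\ .
  \end{equation*}
  Now \eqref{eq:b2} gives $J\le2K$ and $J'\le2K(2\beta+\eta)$. If
  $\beta U_k>\eta$, then $1-e^{-\beta U_k}\in[\eta/2,1]$, so that
  $|\Delta_k|^{4/3}\le V_k\le8\eta^{-2}V_k\,b(U_k)$. Hence
  $J''\le8K\eta^{-2}$. Proposition \ref{prop:variance} yields
  \begin{equation*}
    \limsup\Var F~\le~2K/D+2K\sqrt\eta\ .
  \end{equation*}
  As $D$ and $\eta$ are arbitrary, $\Var F\to0$. By \eqref{eq:tv1} we have
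  $Z_k\le\log(2/\eps)$ with probability at least $\eps/2$, and on this
  event $F\ge1-o(1)$. Thus $F\to1$ in probability.
\end{proof}

We will verify \eqref{eq:global} at two different scales. At the larger
one the relevant quantity is the relative decrease of $Z$ in one step.
With $\psi(z):=\log(1+\beta z_+)$ we put
\begin{equation*}
  a_j~:=~\E\big(\psi(Z_{j-1})-\psi(Z_j)\big)_+\ .
\end{equation*}

\begin{lemma}[Large scale]\label{lem:large}
  For every $N\ge1$ we have
  \begin{equation}\label{eq:sum-a}
    \sum_{j=1}^Na_j~\le~\log\big(1+\beta\log|G|\big)+\beta N\ .
  \end{equation}
  Moreover, if $S\subset[k]$ has $r\ge1$ elements and $\ell\ge0$, then
  \begin{equation}\label{eq:large}
    \E\Big(\Theta_S-\frac{2r}{m}\,a_{k-r+1}-4r\beta\ell\Big)_+~\le~(2r+1)e^{-\ell}\ .
  \end{equation}
\end{lemma}

\begin{proof}
  By \eqref{eq:decreasing} we have $\E(Z_j-Z_{j-1})_+\le1$, so that
  $a_j\le\E\psi(Z_{j-1})-\E\psi(Z_j)+\beta$. Summation gives
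  \eqref{eq:sum-a}.

  To prove \eqref{eq:large}, let $A=[k]\setminus S$ and add the elements
  of $S$ to $A$ one at a time. By Corollary \ref{cor:submodular} there is
  an event $\cN$ with $\PP(\cN)\le(2r+1)e^{-\ell}$, outside of which
  $Z(A+i)\ge-\ell$ for all $i\in S$ and
  \begin{equation}\label{eq:sandwich}
    -\ell~\le~Z(A)-Z_k~\le~\sum_{i\in S}\big(Z(A)-Z(A+i)\big)+r\ell\ .
  \end{equation}
  Let us set
  \begin{gather*}
    y=\beta Z(A)_+\ ,\qquad y'=\beta(Z_k)_+\ ,\\
    \xi_i=\big(\psi(Z(A))-\psi(Z(A+i))\big)_+\ ,\qquad
    \kappa=\sum_{i\in S}\xi_i+2r\beta\ell\ .
  \end{gather*}
  Outside $\cN$, using $1-e^{-x}\le x_+$, we find
  \begin{equation*}
    \beta\big(Z(A)-Z(A+i)\big)~\le~y-\beta Z(A+i)_++\beta\ell
    ~\le~(1+y)\,\xi_i+\beta\ell\ .
  \end{equation*}
  Thus \eqref{eq:sandwich} implies $-\kappa\le y-y'\le(1+y)\kappa$.

  We claim that $|F-F^S|=|e^{-y'}-e^{-y}|\le2\kappa$ outside $\cN$. This
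  is clear if $y'\ge y$ or $\kappa>1/2$. Otherwise $1+y\le2(1+y')$, and
  \begin{equation*}
    e^{-y'}-e^{-y}~\le~(y-y')e^{-y'}~\le~2\kappa(1+y')e^{-y'}~\le~2\kappa\ .
  \end{equation*}

  By \eqref{eq:rotate}, the conditional expectation $\E[\xi_i\,|\,g_S]$ is
  a conjugation invariant function of $g_i$ alone, with mean $a_{k-r+1}$.
  By \eqref{eq:class} it is at most $a_{k-r+1}/m$. Since $|F-F^S|\le1$, we
  conclude that
  \begin{equation*}
    \Theta_S~\le~\frac{2r}{m}\,a_{k-r+1}+4r\beta\ell+\PP(\cN\,|\,g_S)\ .\qedhere
  \end{equation*}
\end{proof}

At the smaller scale we cannot afford the loss $\ell$, and we use instead
\begin{equation*}
  \tau_j~:=~\max_{s\in\supp\mu}\norm{\mu_{j-1}*\delta_s-\mu_j}_{\TV}\ .
\end{equation*}
This sequence is non-increasing, because convolution contracts the total
variation norm.

\begin{lemma}[Small scale]\label{lem:small}
  For every $\beta\in(0,1/2]$ and $k\ge1$ we have
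  \begin{equation}\label{eq:tau}
    m\,\tau_k~\le~\PP(V_k<1/2)+2\sqrt{2\cD_k^\beta/\beta}\ .
  \end{equation}
  Moreover, if $S\subset[k]$ has $r\ge1$ elements, then
  \begin{equation}\label{eq:small}
    \Theta_S~\le~r\beta+r(r+3)\,\tau_{k-r+1}\ .
  \end{equation}
\end{lemma}

\begin{proof}
  The norm $\norm{\mu_{k-1}*\delta_s-\mu_k}_{\TV}$ equals
  $\E\big(1-R_{k-1}(X_{k-1},s)\big)_+$ and is a conjugation invariant
  function of $s$. By \eqref{eq:class} we obtain
  $m\tau_k\le\E(1-e^{-U_k})_+$. Since
  $(1-e^{-u})_+\le2|1-e^{-u/2}|$, the bound \eqref{eq:tau} follows from
  \eqref{eq:b1} and the Cauchy--Schwarz inequality.

  For \eqref{eq:small} write $\tau=\tau_{k-r+1}$ and $A=[k]\setminus S$.
  Let $A\subset B\subset[k]$ and $i\in[k]\setminus B$. As $\mu$ commutes
  with every point mass, the law of $X_B^i$ given $g_S$ has the form
  $\mu_{|A|}*\delta_{s_1}*\dots*\delta_{s_p}$ with $s_1,\dots,s_p\in\supp\mu$
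  and $p=|B\setminus A|$. By the triangle inequality it is within $r\tau$
  of $\mu_{|B|}$ in total variation.

  For two probability measures $\nu,\nu'$ the set where
  $|\log(\nu/\nu')|>1$ has $\nu$-measure at most
  $3\norm{\nu-\nu'}_{\TV}$. We apply this to $\nu=\mu_{|B|}*\delta_{g_i}$
  and $\nu'=\mu_{|B|+1}$ and obtain from \eqref{eq:rotate} that
  \begin{equation*}
    \PP\big(|Z(B)-Z(B+i)|>1\,\big|\,g_S\big)~\le~(r+3)\tau\ .
  \end{equation*}
  Adding the elements of $S$ one at a time, we see that $|Z(A)-Z_k|\le r$
  outside an event of conditional probability at most $r(r+3)\tau$. This
  gives \eqref{eq:small}.
\end{proof}

We can now prove the following result, which contains Theorem
\ref{thm:main}. Let us set
\begin{equation*}
  h~:=~\frac{\log|G|}{1+\log(1/\lambda)}~\le~\log|G|\ .
\end{equation*}

\begin{theorem}\label{thm:general}
  Consider a sequence of walks satisfying Assumption \ref{ass:standing}
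  with $\log(2+h)=o(\tmix)$. Then the sequence exhibits cutoff if and only
  if $(1-\lambda)\,\tmix\to\infty$.
\end{theorem}

\begin{proof}
  The hypothesis implies $\tmix\to\infty$, so we may assume $\lambda>0$.
  Necessity of the product condition is standard. Indeed, testing
  $\mu_k-\pi$ against a normalized character gives $\lambda^k\le2d(k)$.
  Thus cutoff forces $\tmix\log(1/\lambda)\to\infty$, and hence
  $(1-\lambda)\tmix\to\infty$.

  Conversely, assume that the product condition holds and cutoff fails.
  Along a subsequence we then have
  $\tmix(1-\eps)\le(1-5\delta)\tmix(\eps)$ for some $\eps\in(0,1/4)$ and
  $\delta\in(0,1/8)$. Put $N=\tmix(\eps)-1\ge\tmix-1$. Eventually
  \begin{equation}\label{eq:plateau}
    \eps~<~d(k)~\le~1-\eps\qquad\text{for all }k\in[(1-4\delta)N,N]\ ,
  \end{equation}
  while $(1-\lambda)N\to\infty$ and $\log(2+h)=o(N)$. We will show that
  $d(N)\to0$, which is a contradiction. After passing to a further
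  subsequence, either $\lambda\le1/e$ throughout or $\lambda>1/e$
  throughout.

  \smallskip\noindent\emph{Step 1. Concentration at the large scale.} Set
  \begin{equation*}
    \beta~:=~\frac{1}{\sqrt N\,\max(1,\log(1/\lambda))}\ ,\qquad
    \bar a_k~:=~\sum_{r=1}^k2^{-r}a_{k-r+1}\ .
  \end{equation*}
  For large $N$ we have $\beta\log|G|\le h$. So \eqref{eq:sum-a} gives
  $\sum_{k\le N}\bar a_k=o(N)$, and Lemma \ref{lem:dissipation} gives
  $\sum_k\cD_k^\beta\le1$. The interval $[(1-4\delta)N,(1-3\delta)N]$
  contains at least $\delta N/2$ integers. By Markov's inequality we can
  choose one of them, $k_1$, such that
  \begin{equation}\label{eq:good}
    \cD_{k_1}^\beta~\le~\frac{6}{\delta N}\qquad\text{and}\qquad\bar a_{k_1}\to0\ .
  \end{equation}
  In particular $a_{k_1-r+1}\to0$ for each fixed $r$. We apply
  \eqref{eq:large} with $\ell=N^{1/4}$. Then $\beta\ell\to0$ and
  $e^{-\ell}=o(N^{-D})$ for every $D$, so \eqref{eq:global} holds at time
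  $k_1$. Proposition \ref{prop:concentration} shows that
  \begin{equation}\label{eq:step1}
    \beta\,(Z_{k_1})_+~\longrightarrow~0\qquad\text{in probability}\ .
  \end{equation}
  If $\lambda\le1/e$, then \eqref{eq:tv2} with $L=1/\beta$ gives
  \begin{equation*}
    d(N)~\le~o(1)+\lambda^{\delta N-\sqrt N/2}~\longrightarrow~0\ ,
  \end{equation*}
  and we are done.

  \smallskip\noindent\emph{Step 2. Concentration at the small scale.} Now
  let $\lambda>1/e$, so that $\beta=N^{-1/2}$. By \eqref{eq:step1} we have
  $\PP(V_{k_1}<1/2)\to0$, and by \eqref{eq:good} we have
  $\cD_{k_1}^\beta/\beta\to0$. Hence \eqref{eq:tau} gives
  $\tau_{k_1}\to0$.

  Put $M=(1-\lambda)N$ and $\beta'=M^{-1/2}\to0$. By Lemma
  \ref{lem:dissipation} there is an integer
  $k_2\in[(1-2\delta)N,(1-\delta)N]$ with
  $\cD_{k_2}^{\beta'}\le2/(\delta N)$. For each fixed $r$ we eventually
  have $\tau_{k_2-r+1}\le\tau_{k_1}$. Thus \eqref{eq:small} shows that
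  \eqref{eq:global} holds at time $k_2$ for the parameter $\beta'$. A
  second application of Proposition \ref{prop:concentration} yields
  $\PP(Z_{k_2}>\sqrt M)\to0$. Finally, \eqref{eq:tv2} gives
  \begin{equation*}
    d(N)~\le~o(1)+\exp\big(\sqrt M/2-\delta M\big)~\longrightarrow~0\ .\qedhere
  \end{equation*}
\end{proof}

\section{Applications and a counterexample}\label{sec:examples}

In this section we first apply our criterion and then show that it is
sharp. For groups of Lie type we use the character estimates of Gluck
\cite{Glu93,Glu95}. They provide absolute constants $c_0<1$ and $c_1$ such
that for every finite simple group of Lie type over $\F_q$, every element
$g\neq1$ and every non-trivial irreducible character $\chi$,
\begin{equation}\label{eq:gluck}
  \frac{|\chi(g)|}{\chi(1)}~\le~\min\big(c_0,\;c_1q^{-1/2}\big)\ .
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:lie}]
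  Since $G$ is simple, $C$ generates $G$. By \eqref{eq:lambda} and
  \eqref{eq:gluck} we have $\lambda\le q^{-c}$ for an absolute constant
  $c>0$. So Assumption \ref{ass:standing} holds with $m=1$, and the
  product condition follows from $\tmix\to\infty$. As
  $\log|G|=O(r^2\log q)$, we get $h=O(r^2)$, and hence
  $\log(2+h)=O(\log(2r))=o(\tmix)$. Now Theorem \ref{thm:general}
  applies. The last assertion follows from \eqref{eq:counting}.
\end{proof}

If a matrix in $SL_n(q)$ has an eigenspace of codimension $\sigma$, its
conjugates differ from a fixed scalar by matrices of rank $\sigma$. There
are at most $q^{2n\sigma}$ of these. Since $\log|PSL_n(q)|\asymp n^2\log q$,
this justifies the example given after Corollary \ref{cor:lie}.

The criterion also applies when no useful formula for $\mu_k$ is
available.

\begin{example}
  Fix $p\ge2$ and $q$, and let $\mu$ be uniform on the non-zero pure
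  tensors in $G=(\F_q^n)^{\otimes p}$. These form a conjugacy class of
  $\Gamma=G\rtimes GL_n(q)^p$. A non-trivial character of $G$ is given by
  a non-zero $p$-linear form. Inserting $p-1$ random non-zero vectors
  leaves a non-zero linear form with probability at least $2^{1-p}$.
  Hence $\lambda\le\max\big(1-2^{1-p},\,1/(q^n-1)\big)$. By
  \eqref{eq:counting}, $\tmix$ is at least of order $n^{p-1}$, while
  $\log\log|G|=O(\log n)$. So sums of random rank one tensors exhibit
  cutoff as $n\to\infty$.
\end{example}

We finish with a walk that mixes as soon as two of its steps are in a
special relative position, and not before. Its mixing profile is that of
the birthday problem.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
  Let $k$ be large and $n=k^2$. We first choose a set
  $\Omega\subset\{0,1\}^{\Z_n}$ such that any prescription of $3k$
  coordinates is matched by some $\omega\in\Omega$. A sample of $16^k$
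  independent uniform points fails to have this property with probability
  at most $(2n)^{3k}\exp(-2^k)<1$. We enlarge a good sample so that it is
  invariant under the group $\Z_n\times\Z_2$ of cyclic shifts and
  complementation. Then $8^k\le|\Omega|\le2n\,16^k$.

  Let $q$ be a prime with $|\Omega|^2\le q\le2|\Omega|^2$ and put
  $G=\F_q^\Omega$, so that $\log\log|G|\asymp k$. For $i\in\Z_n$ and
  $c\in\{0,1\}$ let $A_{i,c}=\{\omega\in\Omega:\omega_i=c\}$. These sets
  are distinct and have size $|\Omega|/2$. Let $C$ consist of the vectors
  in $G$ whose support equals one of the $A_{i,c}$. This is a conjugacy
  class of
  \begin{equation*}
    \Gamma~=~G\rtimes\big((\F_q^*)^\Omega\rtimes(\Z_n\times\Z_2)\big)\ .
  \end{equation*}
  A uniform element of $C$ is obtained by choosing a uniform label $(i,c)$
  and then independent uniform non-zero entries on $A_{i,c}$.

  The eigenvalue of the walk associated with $\xi\in\F_q^\Omega$ is the
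  average over the labels of $(1-q)^{-|A_{i,c}\cap\supp\xi|}$. If
  $\xi\neq0$, the intersection is non-empty for at least half of the
  labels. Thus $C$ generates $G$ and $\lambda\le3/4$.

  Let $E_j$ be the event that, for some $i$, both $(i,0)$ and $(i,1)$
  occur among the first $j$ labels. Given a sequence of labels in $E_j$,
  the sum of two such steps is uniform on $(\F_q^*)^\Omega$. So the
  conditional law of $X_j$ is within $|\Omega|/q$ of $\pi$. If $E_j$ does
  not occur and $j\le3k$, some $\omega\in\Omega$ lies in none of the
  chosen sets, and the corresponding entry of $X_j$ vanishes. The vectors
  with a vanishing entry have $\pi$-measure at most $|\Omega|/q$. We
  conclude that
  \begin{equation*}
    \big|d(j)-\PP(E_j^c)\big|~\le~1/|\Omega|\qquad\text{for all }j\le3k\ .
  \end{equation*}
  Two given labels are complementary with probability $1/(2k^2)$. The
  usual Poisson approximation in the birthday problem therefore gives
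  \begin{equation*}
    \lim_{k\to\infty}d(\lfloor xk\rfloor)~=~e^{-x^2/4}\qquad\text{for all }x\in[0,3]\ .
  \end{equation*}
  Since $2\sqrt{\log4}<3$, we obtain
  $\tmix\sim2\sqrt{\log4}\;k\asymp\log\log|G|$, and there is no cutoff.
\end{proof}

\end{document}
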